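\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[De Giorgi's planar conjecture and sharp Harnack inequalities]{De Giorgi's planar continuity conjecture and sharp Harnack inequalities via dual weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1995 De Giorgi conjectured that weak solutions of $\dv(A\nabla u)=0$ in the plane are continuous if $K^{-1}I\le A\le I$ and $\exp(\sqrt K)$ is integrable. Onninen and Zhong [Ann. Sc. Norm. Super. Pisa \textbf{6} (2007)] obtained continuity when $\exp(\gamma\sqrt K)$ is integrable for some $\gamma>1$. We prove the conjecture and locate the exact threshold by an integral test. In particular, integrability of $\exp(\gamma\sqrt K/\log\log(e^e+K))$ forces continuity if and only if $\gamma\ge\pi/2$. In every dimension we also show that the Harnack constant in the theorem of Fabes, Kenig and Serapioni is at most $\exp(C[w]_{A_2}^{1/2})$, and that this is sharp. The proof of the Harnack bound adapts the argument by which Claros obtained weighted Poincar\'e--Sobolev inequalities with the sharp power of the Muckenhoupt constant.
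\end{abstract}

\maketitle

\section{Introduction}

A basic question about degenerate elliptic equations is how much degeneracy the De Giorgi--Nash--Moser theory can tolerate. Let $\Omega\subset\R^n$ be open, $n\ge2$, and consider
\begin{equation}\label{eq}
\dv(A(x)\nabla u)=0,\qquad \lambda(x)|\xi|^2\le A(x)\xi\cdot\xi\le\Lambda(x)|\xi|^2,
\end{equation}
where $A$ is symmetric and measurable and $0<\lambda\le\Lambda<\infty$ almost everywhere. When $\lambda$ and $\Lambda$ are constants, Moser's Harnack inequality \cite{Mo61} holds with constant $\exp(c_n\sqrt{\Lambda/\lambda})$, by the work of Bombieri and Giusti \cite{BG}. Trudinger \cite{Tr} proved a Harnack inequality for $\Lambda\in L^p$ and $\lambda^{-1}\in L^q$ with $\frac1p+\frac1q<\frac2n$. Bella and Sch\"affner \cite{BS} reached $\frac1p+\frac1q<\frac2{n-1}$, and coarse-grained versions of these conditions are treated in \cite{AADKM,AAKT}. Under such hypotheses the Harnack constant may blow up as the ball shrinks, and continuity does not follow.

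In 1995 De Giorgi \cite{DG} conjectured that continuity is restored by exponential integrability of the degeneracy; his conjectures are recorded in \cite{Zh}, where discontinuous solutions under weaker conditions are constructed. For $n\ge3$ this expectation was recently refuted by Guerra \cite{Gu}, who showed that the exponentially small H\"older exponent given by \cite{BG} is sharp. In the plane, De Giorgi considered
\begin{equation}\label{plane}
n=2,\qquad \frac{|\xi|^2}{K(x)}\le A(x)\xi\cdot\xi\le|\xi|^2,
\end{equation}
and conjectured that all weak solutions are continuous if $\int_\Omega\exp(\sqrt K)\,dx<\infty$. The best result that we know of is the following.

\begin{theorem}[\cite{OZ}]\label{thmOZ}
Assume \eqref{plane} and $\int_\Omega\exp(\gamma\sqrt K)\,dx<\infty$ for some $\gamma>1$. Then the weak solutions of \eqref{eq} are continuous.
\end{theorem}

Our main result, Theorem \ref{main}, goes beyond Theorem \ref{thmOZ} in three respects. It allows every $\gamma>0$, which proves the conjecture. It determines the exponent in the modulus of continuity, up to an absolute factor, for small $\gamma$. It also shows that De Giorgi's condition is not the true borderline, and replaces it with a necessary and sufficient one.

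A different way to control the degeneracy was introduced by Fabes, Kenig and Serapioni \cite{FKS}. They proved Harnack's inequality and H\"older continuity when $\lambda$ and $\Lambda$ are multiples of a weight $w\in A_2$; see \cite{CW} for two weights. The dependence on $[w]_{A_2}$ of the underlying Poincar\'e--Sobolev inequalities is now well understood \cite{PR,Cl,LW}. As far as we know, that of the Harnack constant has not been determined. We determine it in Theorem \ref{harnack} and Proposition \ref{sharp}.

Our starting point for Harnack's inequality is the paper of Claros \cite{Cl}, which builds on \cite{He,CF}. There the oscillation of a function is first bounded by an unweighted fractional integral of its gradient. This integral is split at a free radius, and the two parts are estimated by a maximal function and by H\"older's inequality against the dual weight. The result is the sharp power of the Muckenhoupt constant, which is $\frac12$ for quadratic energies. We apply this scheme to powers and logarithms of solutions, in a two-weight form. For De Giorgi's problem we work on circles, and a dual weight estimate also appears. We apply that estimate on very long annuli, with a new test function that follows the maximum and the minimum of the solution from scale to scale.

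The results are stated in Section \ref{S2}, and Section \ref{S3} contains the definitions and standard tools. Harnack's inequality is proved in Section \ref{S4} and the planar continuity theorem in Section \ref{S5}. The examples showing optimality are in Section \ref{S6}.

\section{Statement of the results}\label{S2}

Throughout, suprema, infima and oscillations are essential ones.

\subsection{Continuity in the plane}
We measure the degeneracy by the condition
\begin{equation}\label{orlicz}
\exp\left(\frac{\sqrt K}{L(K)}\right)\in L^1_{\rm loc}(\Omega),
\end{equation}
where $L:[1,\infty)\to(0,\infty)$ is a $C^1$ function such that, for some $C_L\ge0$,
\begin{equation}\label{slow}
0\le sL'(s)\le\frac{C_L}{\log(es)},\qquad s\ge1.
\end{equation}
De Giorgi's hypothesis is the case $L=1$. For $0<r<1/e$ we put
\[
\mathcal I_L(r)=\int_1^{\log(1/r)}e^{-\frac\pi2L(s)}\,\frac{ds}s .
\]

\begin{theorem}\label{main}
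Let $L$ satisfy \eqref{slow}. Conditions \eqref{plane} and \eqref{orlicz} imply the continuity of all weak solutions of \eqref{eq} if and only if
\begin{equation}\label{test}
\int_1^\infty e^{-\frac\pi2L(s)}\,\frac{ds}s=\infty .
\end{equation}
More precisely, the following statements hold.
\begin{enumerate}
\item[(a)] There is $c>0$, depending only on $C_L$, with the following property. If \eqref{plane} and \eqref{orlicz} hold, $u$ is a weak solution and $S\subset\Omega$ is compact, then there are $C,r_0>0$ such that
\[
\osc_{B(x,r)}u\le Ce^{-c\,\mathcal I_L(r)},\qquad x\in S,\quad 0<r<r_0 .
\]
\item[(b)] There is an absolute constant $L_0$ with the following property. If $\sup L>L_0$, then on some disc $B(0,r_0)$ there are a matrix satisfying \eqref{plane} and \eqref{orlicz} and a bounded weak solution $u$ such that
\[
\osc_{B(0,r)}u\ge e^{-10\,\mathcal I_L(r)},\qquad 0<r<r_0 .
\]
\end{enumerate}
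\end{theorem}

If \eqref{test} fails, then $\sup L=\infty$. The first assertion therefore follows from (a) and (b). Taking $L=1/\gamma$ we obtain De Giorgi's conjecture.

\begin{corollary}\label{corDG}
Assume \eqref{plane} and $\exp(\gamma\sqrt K)\in L^1_{\rm loc}(\Omega)$ for some $\gamma>0$. Then every weak solution is continuous, with local modulus of continuity
\[
C\Big(\log\frac1r\Big)^{-\beta},\qquad \beta=c\,e^{-\frac{\pi}{2\gamma}},
\]
where $c>0$ is absolute. For $\gamma<1/L_0$ this is false with any $\beta>10\,e^{-\frac\pi{2\gamma}}$.
\end{corollary}

The choice $L(s)=\gamma^{-1}\log\log(e^e+s)$ exhibits a critical constant.

\begin{corollary}
Under \eqref{plane}, the condition
\[
\exp\left(\frac{\gamma\sqrt K}{\log\log(e^e+K)}\right)\in L^1_{\rm loc}(\Omega)
\]
implies the continuity of all weak solutions if and only if $\gamma\ge\pi/2$.
\end{corollary}

\begin{remark}
For degenerate equations, the notion of solution may depend on the class of test functions. This does not affect Theorem \ref{main}. By Proposition \ref{distr}, it applies to every distributional solution of locally finite energy.
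\end{remark}

\subsection{Harnack's inequality with the sharp $A_2$ bound}
We write $r(B)$ for the radius of a ball $B$ and $f_B$ for the Lebesgue average of $f$ over $B$.

\begin{definition}
For a ball $B$ and $0<\delta\le1$, let
\[
[\Lambda,\lambda]_{\delta,B}=\sup_{B'\subset3B}\left(\frac{r(B')}{r(B)}\right)^{2-2\delta}\Lambda_{B'}\,(\lambda^{-1})_{B'},
\]
where the supremum is over balls.
\end{definition}

For $\delta=1$ this is the local two-weight $A_2$ constant. For $\delta<1$ the $A_2$ product is allowed to blow up on small balls.

\begin{theorem}\label{harnack}
Let $n\ge2$, $0<\delta\le1$ and $[\Lambda,\lambda]_{\delta,B}<\infty$. Then every nonnegative weak solution of \eqref{eq} in $3B$ satisfies
\[
\sup_Bu\le\exp\big(C(n,\delta)\,[\Lambda,\lambda]_{\delta,B}^{1/2}\big)\inf_Bu .
\]
In particular, if $\lambda=w\in A_2$ and $\Lambda=K_0w$ with $K_0$ constant, the Harnack constant is at most $\exp\big(c_n\sqrt{K_0[w]_{A_2}}\big)$.
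\end{theorem}

\begin{remark}
No doubling or $A_\infty$ condition is assumed. For constant $\lambda$ and $\Lambda$ we recover the bound of \cite{BG}. By H\"older's inequality, Trudinger's condition implies ours with $2\delta=2-n(\frac1p+\frac1q)$. We do not recover the results of \cite{BS,AADKM,AAKT}, whose hypotheses are of a different kind.
\end{remark}

\begin{corollary}\label{holder}
If $\Lambda_B(\lambda^{-1})_B\le Q$ for all balls $B\subset\Omega$, then the weak solutions of \eqref{eq} are locally H\"older continuous with exponent $\exp(-c_n\sqrt Q)$.
\end{corollary}

Both bounds are optimal in every dimension.

\begin{proposition}\label{sharp}
Let $n\ge2$ and let $Q$ be large, depending on $n$.
\begin{enumerate}
\item[(a)] There are a weight with $[w]_{A_2}\le Q$ and a positive solution of $\dv(w\nabla u)=0$ in $B(0,3)$ such that $\sup_{B(0,1)}u\ge e^{c\sqrt Q}\inf_{B(0,1)}u$.
\item[(b)] There are an equation as in Corollary \ref{holder} and a weak solution that is not locally H\"older continuous with exponent $\exp(-c_n'\sqrt Q)$.
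\end{enumerate}
\end{proposition}

For $n\ge3$, part (b) also follows from \cite{Gu}. For $n=2$ it contrasts with the uniformly elliptic case, where the optimal exponent is $\sqrt{\lambda/\Lambda}$ \cite{PS}.

\section{Preliminaries and known results}\label{S3}

A function $u\in W^{1,1}_{\rm loc}(\Omega)$ has \emph{locally finite energy} if $A\nabla u\cdot\nabla u\in L^1_{\rm loc}(\Omega)$. Such a function is a \emph{weak solution} if
\begin{equation}\label{weak}
\int_\Omega A\nabla u\cdot\nabla\varphi\,dx=0
\end{equation}
for every compactly supported $\varphi\in W^{1,1}(\Omega)$ of finite energy. For a weight $w$ we write $w(E)=\int_Ew$ and $[w]_{A_2}=\sup_Bw_B(w^{-1})_B$. We abbreviate $B_\rho=B(0,\rho)$.

Let $I_1g(x)=\int g(y)|x-y|^{1-n}dy$. For $f\in W^{1,1}(B)$ we have the subrepresentation formula
\begin{equation}\label{subrep}
|f-f_B|\le c_nI_1(|\nabla f|\chi_B)\qquad\text{a.e. in }B .
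\end{equation}
By the Besicovitch covering theorem, the centered maximal operator of any Radon measure is of weak type $(1,1)$ for that measure, with a dimensional constant.

We use the lemma of Bombieri and Giusti \cite{BG} in the form given by Moser \cite{Mo71}, and recall its short proof.

\begin{lemma}\label{BGlemma}
Let $C_0\ge1$, $a>0$, and let $\nu$ be an absolutely continuous measure on $B_{3/2}$ of mass at most one. Let $v$ be bounded, with $\int|v|\,d\nu\le C_0$ and
\[
\sup_{B_\rho}e^{sv}\le\frac{C_0}{(\rho'-\rho)^a}\int_{B_{\rho'}}e^{sv}\,d\nu,\qquad 0<s\le1,\quad 1\le\rho<\rho'\le\tfrac32 .
\]
Then $\sup_{B_1}v\le C(C_0,a)$.
\end{lemma}

\begin{proof}
Let $\phi(\rho)=\sup_{B_\rho}v_+$, $T=\phi(\rho')$ and $Y=2C_0(\rho'-\rho)^{-a}$. If $T>2C_0Y^2$, take $s=\frac2T\log\frac T{2C_0}\le1$. Splitting the integral at $v=T/2$ bounds it by $2e^{sT/2}$, so $\phi(\rho)\le\frac T2+\frac1s\log Y\le\frac34T$. Thus $\phi(\rho)\le\frac34\phi(\rho')+2C_0Y^2$ in all cases. Iterate along $\rho_j=\frac32-\frac12\vartheta^j$, with $\vartheta<1$ and $\vartheta^{2a}>\frac34$.
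\end{proof}

In the plane we need two more facts. The first goes back to Piccinini and Spagnolo \cite{PS}: under \eqref{plane}, in any orthonormal basis,
\begin{equation}\label{split}
A\xi\cdot\xi=\frac{(A\xi)_1^2}{a_{11}}+\frac{\det A}{a_{11}}\,\xi_2^2\ge(A\xi)_1^2+\frac{\xi_2^2}K .
\end{equation}
The second is the classical maximum principle on circles.

\begin{lemma}\label{circles}
Let $n=2$ and let $u$ be a weak solution in $B(x_0,R)$. For almost every $r<R$, the restriction of $u$ to $\partial B(x_0,r)$ is absolutely continuous, with maximum $\sup_{B(x_0,r)}u$ and minimum $\inf_{B(x_0,r)}u$. In particular, $u$ is locally bounded.
\end{lemma}

\begin{proof}
For almost every $r$ the restriction is absolutely continuous and equals the trace of $u$. If $k$ is its maximum, then $\varphi=(u-k)_+\chi_{B(x_0,r)}$ is admissible in \eqref{weak}. This gives $\varphi=0$, so $\sup_{B(x_0,r)}u\le k$. The opposite inequality holds for almost every $r$ by Fubini's theorem, because the monotone function $r\mapsto\sup_{B(x_0,r)}u$ has at most countably many jumps. The same applies to $-u$.
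\end{proof}

\section{A two-weight Hedberg inequality and Harnack's inequality}\label{S4}

In this section $C$ depends only on $n$ and $\delta$. After rescaling, and multiplying $A$ by a constant, we may assume that $B=B_1$ and $\Lambda(B_3)=1$. Put
\[
\Theta=[\Lambda,\lambda]_{\delta,B}\ge1,\qquad\sigma=\lambda^{-1},\qquad q=2+\frac{2\delta}{n-1},\qquad p=1+\frac\delta n .
\]
Then $\sigma(B_3)\le C\Theta$. The next lemma is a two-weight version of \cite[Lemma 4.1]{Cl}. We take the maximal function with respect to $\Lambda$, which is why no doubling is needed.

\begin{lemma}\label{hedberg}
Let $g\ge0$ vanish outside $B_2$, with $\int g^2\lambda=1$, and let
\[
G(x)=1+\sup_{0<r\le1}\frac1{\Lambda(B(x,r))}\int_{B(x,r)}g^2\lambda .
\]
Then $I_1g\le C\sqrt\Theta\,G^{1/q}$ in $B_2$.
\end{lemma}

\begin{proof}
Let $x\in B_2$, $r\le1$ and $B'=B(x,r)\subset B_3$. H\"older's inequality gives
\[
r\,g_{B'}\le r\,(\sigma_{B'}\Lambda_{B'})^{1/2}G(x)^{1/2}\le r^\delta\sqrt\Theta\,G(x)^{1/2},
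\]
and also $\int g\le\sigma(B_3)^{1/2}\le C\sqrt\Theta$. Split $I_1g(x)$ at a radius $R\le1$, and sum the first estimate over $r=2^{-k}R$, $k\ge0$. We get
\[
I_1g(x)\le C\sqrt\Theta\,\big(R^\delta G(x)^{1/2}+R^{1-n}\big).
\]
Now choose $R^{n-1+\delta}=G(x)^{-1/2}$.
\end{proof}

\begin{proposition}\label{PS}
For $1\le\rho\le2$ and $f\in W^{1,1}(B_\rho)$,
\[
\|f-f_{B_\rho}\|_{L^{2p}(B_\rho,\Lambda)}+\|f-f_{B_\rho}\|_{L^p(B_\rho)}\le C\sqrt\Theta\,\|\nabla f\|_{L^2(B_\rho,\lambda)} .
\]
\end{proposition}

\begin{proof}
The weak type inequality gives $\Lambda(\{x\in B_2:G>s\})\le C/s$. Since $2p<q$, we have $\int_{B_2}G^{2p/q}\Lambda\le C$. The first term is thus controlled by \eqref{subrep} and Lemma \ref{hedberg}. Since $p<\frac n{n-1}$, the second is at most $C\|\nabla f\|_{L^1(B_\rho)}\le C\sigma(B_3)^{1/2}\|\nabla f\|_{L^2(B_\rho,\lambda)}$.
\end{proof}

We run Moser's iteration on the weighted and unweighted norms together. Comparing one with the other, or applying the Sobolev inequality to a function times a cutoff, would cost a power of $\Theta$ at each step.

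\begin{proof}[Proof of Theorem \ref{harnack}]
By adding a constant, which we later send to zero, we may assume $\inf u>0$. By Proposition \ref{PS}, $u\in L^2(B_2,\Lambda)$. Let $\eta$ be a Lipschitz cutoff supported in $B_2$, and let $H$ be Lipschitz and strictly monotone on the range of $u$. Testing with $\eta^2H(u)$ gives
\[
\int\eta^2|H'(u)|\,A\nabla u\cdot\nabla u\le4\int\frac{H(u)^2}{|H'(u)|}|\nabla\eta|^2\Lambda .
\]
Take $H(u)=u^{2s-1}$ if $s\le1$, $s\ne\frac12$. If $s>1$, take $H(u)=u\min(u,T)^{2s-2}$ and let $T\to\infty$. With $m_s=\min(1,|2s-1|)$ we obtain
\begin{equation}\label{cacc}
\int\eta^2u^{2s-2}|\nabla u|^2\lambda\le\frac4{m_s^2}\int u^{2s}|\nabla\eta|^2\Lambda .
\end{equation}
Define
\[
N(s,\rho)=\max\big\{\|u^s\|_{L^2(B_\rho,\Lambda)},\ \|u^s\|_{L^1(B_\rho)}\big\}.
\]
Apply Proposition \ref{PS} to $\min(u,T)^s$, use \eqref{cacc}, and let $T\to\infty$. This yields
\begin{equation}\label{step}
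N(ps,\rho)^{1/p}\le C\Big(1+\frac{|s|\sqrt\Theta}{m_s(\rho'-\rho)}\Big)N(s,\rho'),\qquad1\le\rho<\rho'\le2 .
\end{equation}

Let $0<|s|\le\Theta^{-1/2}$. Suppose first that $s<0$, or that $2s=p^{i+1/2}$ for an integer $i$. Then $m_{p^js}\ge1-p^{-1/2}$ for all $j\ge0$. Use \eqref{step} with exponents $p^js$ and gaps $2^{-j-1}(\rho'-\rho)$ between the radii. The factor at step $j$ is at most $C(2p)^j/(\rho'-\rho)$, and it enters with the power $p^{-j}$. Hence, with $p'=p/(p-1)$,
\[
\sup_{B_\rho}u^s\le\frac{C\,N(s,\rho')}{(\rho'-\rho)^{p'}}\le\frac C{(\rho'-\rho)^{p'}}\Big(\int_{B_{\rho'}}u^{2s}\,d\nu\Big)^{1/2},
\]
where $d\nu=\frac12(\Lambda+|B_3|^{-1})\,dx$ is a probability measure on $B_3$. For the remaining $s>0$ we use an exponent of the above form in $[s/p,s]$, followed by H\"older's inequality. In all cases
\begin{equation}\label{sup}
\sup_{B_\rho}u^{2s}\le\frac C{(\rho'-\rho)^{2pp'}}\int_{B_{\rho'}}u^{2s}\,d\nu,\qquad0<|s|\le\Theta^{-1/2}.
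\end{equation}
In particular, $u$ is bounded in $B_{3/2}$.

For $s=0$ the function $H(u)=1/u$ is bounded, so \eqref{cacc} holds for cutoffs supported in $B_3$. It gives $\|\nabla\log u\|_{L^2(B_2,\lambda)}\le C$. By Proposition \ref{PS}, the two functions
\[
v=\pm\Theta^{-1/2}\big(\log u-(\log u)_{B_2}\big)
\]
satisfy $\int_{B_2}|v|\,d\nu\le C$. By \eqref{sup}, Lemma \ref{BGlemma} applies to both, with constants independent of $\Theta$. Therefore $\osc_{B_1}\log u\le C\sqrt\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
Let $u$ be any weak solution and $\bar u=\max(|u|,1)$. Testing with $\eta^2\operatorname{sgn}(u)(H(\bar u)-H(1))$ shows that $\bar u$ satisfies \eqref{cacc}, and hence \eqref{step}, for $s\ge1$. Iteration from $s=1$ shows that $u$ is locally bounded. If $\overline{3B}\subset\Omega$, Theorem \ref{harnack} with $\delta=1$, applied to $u-\inf_{3B}u$, gives
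\[
\osc_Bu\le\big(1-e^{-C\sqrt Q}\big)\osc_{3B}u .
\]
The claim follows by iterating this inequality.
\end{proof}

\section{Continuity in the plane}\label{S5}

Assume \eqref{plane}. Around a point $x_0$ we use the coordinates
\[
x=x_0+e^{-t}(\cos\theta,\sin\theta).
\]
They are conformal. If $A$ is written in the associated orthonormal frame, then \eqref{plane} and \eqref{weak} keep their form, with $\nabla=(\partial_t,\partial_\theta)$ and the measure $dt\,d\theta$. In this section $\tau=\log t$, and primes denote derivatives in $\tau$. We put $\bar K=\frac1{2\pi}\int_0^{2\pi}K\,d\theta$.

Let $M(\tau)$ and $m(\tau)$ be the supremum and infimum of a solution $u$ over the open disc $B(x_0,e^{-t})$, and let $\omega=M-m$. The functions $M$, $-m$ and $\omega$ are nonincreasing and right continuous. The main step is the following decay estimate.

\begin{proposition}\label{block}
Let $b\ge1$, $\ell=\sqrt b$ and $J=(\tau_0,\tau_0+\ell]$. Let $u$ be a weak solution in a neighbourhood of the closed disc with center $x_0$ and radius $\exp(-e^{\tau_0})$. Suppose that
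\begin{equation}\label{Kbound}
\int_J\Big(\frac{\bar K}{t^2}-b^2\Big)_+d\tau\le1 .
\end{equation}
Then, with an absolute constant $c>0$,
\[
\omega(\tau_0)\ge\big(1+c\,\ell\,e^{-\pi b/4}\big)\,\omega(\tau_0+\ell).
\]
\end{proposition}

\begin{proof}
Let $h=\frac12\omega(\tau_0+\ell)$ and $\Delta=\omega(\tau_0)-\omega(\tau_0+\ell)$. We may assume $h>0$.

\emph{Step 1: a barrier that follows the maximum.} Fix $a=\frac1{25}$ and $\eps_0>0$. For $\tau\in J$ define
\[
\eps(\tau)=\eps_0+\int_Je^{-a|\tau-s|}\,d(-\omega)(s),\qquad
U(\tau)=M(\tau)+\int_{(\tau_0,\tau]}e^{-a(\tau-s)}\,d(-M)(s).
\]
Both functions are Lipschitz, and $U'=-a(U-M)$ almost everywhere. Since $d(-M)\le d(-\omega)$,
\begin{equation}\label{barrier}
0\le U-M\le\eps,\qquad|U'|\le a\eps,\qquad|\eps'|\le a\eps,\qquad\int_J(\eps-\eps_0)\,d\tau\le50\Delta .
\end{equation}
On the annulus $\{\tau\in J\}$ put
\[
y=U+\eps-u,\qquad z=y+\sqrt{\eps y},\qquad\rho=\sqrt{\eps/y},\qquad E=\{z<h\}.
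\]
By Lemma \ref{circles}, $y\ge\eps$ almost everywhere. Hence $0<\rho\le1$ and $y\le z\le2y$. Regard $z$ as a function of the two variables $u$ and $\tau$. Then $\partial_uz=-(1+\rho/2)$. By \eqref{barrier} and $\eps=\rho^2y$,
\begin{equation}\label{zdot}
|\partial_\tau z|=\Big|\Big(1+\frac\rho2\Big)(U'+\eps')+\frac{\eps'}{2\rho}\Big|\le3a\rho^2y+\frac a2\rho y\le4a\rho z .
\end{equation}

\emph{Step 2: the energy estimate.} Let $\zeta(\tau)=\sin(\pi(\tau-\tau_0)/\ell)$, and let
\[
\varphi=t\zeta^2\Big(\frac1z-\frac1h\Big)_+
\]
on the annulus and $\varphi=0$ elsewhere. Then $\nabla\varphi=(P\nabla u+Re_1)\chi_E$, where $e_1$ is the direction of $t$ and
\[
P=\frac{t\zeta^2(1+\rho/2)}{z^2},\qquad
R=\zeta(\zeta+2\zeta')\Big(\frac1z-\frac1h\Big)-\frac{\zeta^2\,\partial_\tau z}{z^2}.
\]
These coefficients are bounded and $A\le I$, so $\varphi$ is admissible. Write $F=A\nabla u$. By \eqref{weak} and \eqref{split},
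\[
0\ge\iint_E\Big(P\frac{u_\theta^2}K+PF_1^2+RF_1\Big)\,dt\,d\theta\ge\iint_E\Big(P\frac{u_\theta^2}K-\frac{R^2}{4P}\Big)\,dt\,d\theta .
\]
Let $X=|\zeta+2\zeta'|$, so that $\zeta\le X+2|\zeta'|$. By \eqref{zdot} and the Cauchy--Schwarz inequality, on $E$ we have
\[
\frac{z^2R^2}{\zeta^2}\le\big((1+4a\rho)X+8a\rho|\zeta'|\big)^2\le(1+8a\rho+80a^2\rho^2)(X^2+\zeta'^2).
\]
Since $8a+80a^2<\frac12$, the first factor on the right is at most $1+\rho/2$. It cancels against the same factor in $P$; this is the purpose of the term $\sqrt{\eps y}$ in $z$. Thus $R^2/(4P)\le(X^2+\zeta'^2)/(4t)$. As $dt=t\,d\tau$, we obtain
\begin{equation}\label{one}
\iint_E\zeta^2\,\frac{t^2}K\,\frac{u_\theta^2}{z^2}\,d\tau\,d\theta\le\frac14\iint_E(X^2+\zeta'^2)\,d\tau\,d\theta .
\end{equation}

Repeat the construction for $-u$, with the same $\eps$, and call the resulting objects $\tilde y,\tilde z,\tilde E$. The sets $E$ and $\tilde E$ are disjoint, because $z+\tilde z\ge y+\tilde y\ge\omega\ge2h$. Put
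\[
\Gamma=|u_\theta|\Big(\frac{\chi_E}z+\frac{\chi_{\tilde E}}{\tilde z}\Big).
\]
Adding the two versions of \eqref{one} and using $\int_J\zeta\zeta'\,d\tau=0$ gives
\begin{equation}\label{energy}
\iint\zeta^2\,\frac{t^2}K\,\Gamma^2\,d\tau\,d\theta\le\frac\pi2\int_J(\zeta^2+5\zeta'^2)\,d\tau=\frac{\pi\ell}4\Big(1+\frac{5\pi^2}b\Big).
\end{equation}

\emph{Step 3: an unweighted bound on circles.} We claim that
\begin{equation}\label{circ}
\int_0^{2\pi}\Gamma\,d\theta\ge4\log\frac h{12\,\eps(\tau)}\qquad\text{for almost every }\tau\in J .
\end{equation}
This is trivial if $12\eps\ge h$, so assume the contrary. By Lemma \ref{circles} and \eqref{barrier}, $y$ is absolutely continuous on the circle, with minimum at most $2\eps$ and maximum at least $2h$. It therefore crosses the interval $(2\eps,h/2)$ at least twice. Moreover $\{y<h/2\}\subset E$. Hence
\[
\int_0^{2\pi}\frac{|u_\theta|}z\chi_E\,d\theta\ge2\int_{2\eps}^{h/2}\frac{dy}{y+\sqrt{\eps y}}=4\log\frac{\sqrt{h/2}+\sqrt\eps}{(1+\sqrt2)\sqrt\eps}\ge2\log\frac h{12\eps}.
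\]
The same bound holds for $\tilde E$, and \eqref{circ} follows.

\emph{Step 4: the dual weight.} The weight in \eqref{energy} is $t^2/K$. By \eqref{Kbound}, its dual satisfies
\[
\iint\zeta^2\,\frac K{t^2}\,d\tau\,d\theta\le2\pi\Big(\frac{b^2\ell}2+1\Big)\le\pi\ell(b^2+2).
\]
Let $d\mu=\frac2\ell\zeta^2\,d\tau$, which is a probability measure on $J$. By \eqref{circ}, H\"older's inequality on the whole annulus, and \eqref{energy},
\[
\int_J\log\frac h{12\eps}\,d\mu\le\frac1{2\ell}\iint\zeta^2\Gamma\,d\tau\,d\theta\le\frac\pi4\Big(1+\frac{5\pi^2}b\Big)^{1/2}(b^2+2)^{1/2}\le\frac{\pi b}4+C,
\]
with $C$ absolute. Jensen's inequality and \eqref{barrier} now give
\[
\frac h{12}\,e^{-C}e^{-\pi b/4}\le\int_J\eps\,d\mu\le\eps_0+\frac{100\Delta}\ell .
\]
Letting $\eps_0\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
By \eqref{slow},
\begin{equation}\label{Lprop}
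L(s)\le L(1)+C_L\log\log(es),\qquad L(s^6)\le L(s)+C_L\log6 .
\end{equation}
Let $\Phi(K)=\exp(\sqrt K/L(K))$ and $b(t)=2L(t^3)+1$. We claim that for large $t$, depending only on $L$,
\begin{equation}\label{young}
K\le b(t)^2t^2+e^{-2t}\Phi(K)\qquad\text{for all }K\ge1 .
\end{equation}
If $b(t)^2t^2<K\le t^3$, then $\sqrt K/L(K)\ge2t+t/L(t^3)\ge2t+\log K$. If $K>t^3$, then $\sqrt K/L(K)\ge2K^{1/3}+\log K\ge2t+\log K$. This proves \eqref{young}.

Let $I$ be the integral of $\Phi(K)$ over a compact neighbourhood of $S$ in $\Omega$, and let $x_0\in S$. Since $dx=e^{-2t}dt\,d\theta$, inequality \eqref{young} gives
\[
\int_{\tau_0}^\infty\Big(\frac{\bar K}{t^2}-b(t)^2\Big)_+d\tau\le e^{-3\tau_0}I\le1
\]
for a large $\tau_0$ that does not depend on $x_0$. Define recursively
\[
b_j=2L(e^{6\tau_j})+1,\qquad\tau_{j+1}=\tau_j+\sqrt{b_j}.
\]
If $\tau_0$ is large, then $\tau_{j+1}\le2\tau_j$ by \eqref{Lprop}. Hence $b(t)\le b_j$ for $\tau\le\tau_{j+1}$, and Proposition \ref{block} applies on every interval $(\tau_j,\tau_{j+1}]$. Since $\sqrt b\,e^{-\pi b/4}\le1$, it gives
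\[
\omega(\tau_{j+1})\le\exp\big(-c\sqrt{b_j}\,e^{-\pi b_j/4}\big)\,\omega(\tau_j)
\]
with a new absolute constant $c$. On the other hand, by \eqref{Lprop},
\[
\int_{\tau_j}^{\tau_{j+1}}e^{-\frac\pi2L(e^\tau)}\,d\tau\le C(C_L)\sqrt{b_j}\,e^{-\pi b_j/4}\le C(C_L).
\]
We multiply the decay estimates over $j$. The interval $(0,\tau_0)$ and the last incomplete interval only affect the constant in front. Thus
\[
\omega(\tau)\le C\exp\Big(-c(C_L)\int_0^\tau e^{-\frac\pi2L(e^s)}\,ds\Big)\,\omega(\tau_0),\qquad\tau\ge\tau_0 .
\]
For $\tau=\log\log(1/r)$ the integral equals $\mathcal I_L(r)$. Finally, $\omega(\tau_0)$ is bounded uniformly for $x_0\in S$ by Lemma \ref{circles}.
\end{proof}

We now show that the choice of test functions is immaterial. The proof uses the Lipschitz truncation of \cite{AF}, in the spirit of \cite{IS,Zhi}.

\begin{proposition}\label{distr}
Assume \eqref{plane}, \eqref{orlicz} and \eqref{slow}. If $u$ has locally finite energy and \eqref{weak} holds for all $\varphi\in C_c^\infty(\Omega)$, then $u$ is a weak solution.
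\end{proposition}

\begin{proof}
Since $A\le I$, we have $F=A\nabla u\in L^2_{\rm loc}$. Let $\varphi\in W^{1,1}(\Omega)$ have compact support and finite energy. Put $g=|\nabla\varphi|$ and $\psi(s)=\log s\,\log\log s$, and let $s_0$ be large.

Consider a point where $g>s_0$. If $\sqrt K\le\psi(g)$, then $g^2/\psi(g)^2\le A\nabla\varphi\cdot\nabla\varphi$. Otherwise $g^2\le\Phi(K)$, by \eqref{Lprop}. So $g/\psi(g)\in L^2(\{g>s_0\})$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator and $E_s=\{\mathcal Mg>s\}$. For $s\ge s_1=2s_0$ these sets lie in a fixed compact subset of $\Omega$. Integrating $|E_s|\le\frac Cs\int_{\{g>s/2\}}g$ against $s\,\psi(s)^{-2}ds$ shows that $\mathcal Mg/\psi(\mathcal Mg)\in L^2(E_{s_1})$. Consequently
\[
\int_{s_1}^\infty\Big(s\int_{E_s}|F|\Big)\frac{ds}{s\,\psi(s)}\le C\int_{E_{s_1}}|F|\frac{\mathcal Mg}{\psi(\mathcal Mg)}<\infty .
\]
Since $\int^\infty\frac{ds}{s\psi(s)}=\infty$, we get $\liminf_{s\to\infty}s\int_{E_s}|F|=0$.

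There is a $Cs$-Lipschitz function $\varphi_s$ equal to $\varphi$ almost everywhere outside $E_s$. It has compact support in $\Omega$, so $\int F\cdot\nabla\varphi_s=0$. Therefore
\[
\Big|\int F\cdot\nabla\varphi\Big|\le\int_{E_s}|F\cdot\nabla\varphi|+Cs\int_{E_s}|F| .
\]
As $F\cdot\nabla\varphi\in L^1$ and $|E_s|\to0$, the right-hand side tends to zero along a sequence.
\end{proof}

\section{Optimality}\label{S6}

A single construction gives Theorem \ref{main}(b) and Proposition \ref{sharp}(b). It is a planar counterpart of the exponentially slow decay found by Guerra \cite{Gu} for $n\ge3$, with the degeneracy at the origin in the role of the extra dimensions. We prescribe a gradient and a divergence-free field, and then recover the matrix from this pair, as in \cite{IS}.

We use the coordinates $(t,\theta)$ around the origin, for $t>t_0\ge1$. Now $\tau$ denotes either $\log t$ or $t$, and $\dot\tau=d\tau/dt$.

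\begin{lemma}\label{example}
There is an absolute constant $C_*\ge1$ with the following property. Let $\kappa=\kappa(\tau)\ge1$ be of class $C^1$, put
\[
\beta=\frac1{\cosh(\pi\kappa/2)},\qquad\eps=|\kappa'|+\beta+\frac{\dot\tau}\kappa,\qquad M=\exp\Big(-\int_{\tau(t_0)}^\tau\beta\Big),
\]
and suppose that $2C_*\eps\le1$. Define
\[
u(t,\theta)=M\big(1-\beta\cosh(\kappa\theta)\big),\qquad u(t,\pi-\theta)=-u(t,\theta),\qquad|\theta|\le\frac\pi2 .
\]
Then $u$ is a bounded weak solution in $B(0,e^{-t_0})$ of an equation \eqref{eq} with
\[
\Lambda=\frac{e^{-\tau}}{\dot\tau},\qquad\lambda=(1-C_*\eps)\frac{\dot\tau e^{-\tau}}{4\kappa^2}.
\]
\end{lemma}

\begin{proof}
Write $D=\beta M$, $\mathsf c=\cosh(\kappa\theta)$ and $\mathsf s=\sinh(\kappa\theta)$. Define
\[
V(t,\theta)=-\frac{De^{-\tau}}{2\kappa}\,\mathsf s,\qquad V(t,\pi-\theta)=V(t,\theta),\qquad|\theta|\le\frac\pi2 .
\]
Since $u=0$ for $\theta=\pm\frac\pi2$, both $u$ and $V$ are locally Lipschitz in the punctured disc. The field $F=(V_\theta,-V_t)$ is divergence free there. The quantities $|F|$, $|\nabla u|$ and $F\cdot\nabla u$ are invariant under $\theta\mapsto\pi-\theta$, so we compute for $|\theta|\le\frac\pi2$.

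We have $M'=-D$ and $D'=O(\eps)D$, with absolute implicit constants. Hence
\begin{align*}
u_t&=-\dot\tau D\big(1+O(\eps)\mathsf c\big),&u_\theta&=-\kappa D\mathsf s,\\
V_t&=\frac{\dot\tau De^{-\tau}}{2\kappa}\big(\mathsf s+O(\eps)\mathsf c\big),&V_\theta&=-\tfrac12De^{-\tau}\mathsf c .
\end{align*}
Let $Z=\frac14\dot\tau e^{-\tau}D^2\mathsf c^2$. Since $\mathsf c+\mathsf s^2\ge\mathsf c^2$ and $\dot\tau/\kappa\le\eps$, there is an absolute $C$ such that
\begin{gather*}
F\cdot\nabla u=\tfrac12\dot\tau e^{-\tau}D^2\big(\mathsf c+\mathsf s^2+O(\eps)\mathsf c^2\big)\ge(2-C\eps)Z,\\
\Lambda^{-1}|F|^2\le(1+C\eps)Z,\qquad\lambda|\nabla u|^2\le(1-C_*\eps+C\eps)Z .
\end{gather*}
If $C_*\ge3C$, it follows that
\begin{equation}\label{pair}
\Lambda^{-1}|F|^2+\lambda|\nabla u|^2\le F\cdot\nabla u .
\end{equation}
Put $Y=F-\lambda\nabla u$. By \eqref{pair}, $Y\cdot\nabla u\ge\Lambda^{-1}|F|^2>0$ and $Y\cdot F\le|F|^2$. The symmetric matrix
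\[
A=\lambda I+\frac{Y\otimes Y}{Y\cdot\nabla u}
\]
satisfies $A\nabla u=F$. Its smaller eigenvalue is $\lambda$, and its larger one is $(Y\cdot F)/(Y\cdot\nabla u)\le\Lambda$.

It remains to deal with the origin. Since $D\mathsf c\le M\le1$, we have $|u|\le1$ and $F\cdot\nabla u\le C\dot\tau e^{-\tau}$, so the energy is finite. Also $|\nabla u|\le C\kappa=O(t)$, which is integrable against $e^{-t}dt\,d\theta$. Thus $u\in W^{1,1}$ in the original variables.

Let $\varphi$ be a bounded test function. Let $\eta_T(t)$ equal $1$ for $t\le T$, vanish for $t\ge2T$, and be affine in between. Then $\iint F\cdot\nabla(\eta_T\varphi)=0$, because $F$ is locally bounded and divergence free away from the origin. Since $\Lambda\le1$, the energy of $\eta_T$ is at most $2\pi/T$. Letting $T\to\infty$ gives \eqref{weak}. Unbounded test functions are handled by truncation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
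Take $\tau=\log t$ and $\kappa=L(t)-1$, so that $\Lambda=1$. By \eqref{slow},
\[
\kappa\eps\le\frac{C_LL(t)}{\log(et)}+2\kappa e^{-\pi\kappa/2}+\frac1t .
\]
Let $L_0$ be a large absolute constant. If $\sup L>L_0$, then by \eqref{Lprop} we can choose $t_0$ so that $\kappa\ge1$ and $2C_*\kappa\eps\le1$ for $t>t_0$. Lemma \ref{example} gives \eqref{plane} with $K=1/\lambda\ge t$ and
\[
\sqrt K\le2\kappa t(1+C_*\eps)\le(2L(t)-1)\,t .
\]
Since $L(K)\ge L(t)$,
\[
\int_{B(0,e^{-t_0})}\exp\Big(\frac{\sqrt K}{L(K)}\Big)dx\le2\pi\int_{t_0}^\infty e^{-t/L(t)}\,dt<\infty .
\]
Finally, $\beta\le\frac12$ and $\beta\le2e^{\pi/2}e^{-\frac\pi2L(t)}\le10\,e^{-\frac\pi2L(t)}$. For $r=e^{-t}$ we conclude that
\[
\osc_{B(0,r)}u\ge2M(1-\beta)\ge M\ge e^{-10\,\mathcal I_L(r)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
(a) Let $w=w(x_1)$ take the values $Q$ and $1$ on alternating intervals of length $Q^{-1/2}$. Then $[w]_{A_2}\le Q$. Let $g$ solve $(wg')'=wg/9$ with $g(-3)=1$ and $g'(-3)=0$. The function $u=g(x_1)\cos(x_2/3)$ is a positive solution in $B(0,3)$, and both $g$ and $wg'$ are nondecreasing.

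Suppose that an interval on which $w=Q$ starts at $s$. Across this interval $wg'$ increases by at least $Q^{1/2}g(s)/9$. Across the next one, where $w=1$, the function $g$ therefore increases by at least $g(s)/9$. There are at least $\sqrt Q-2$ such pairs of intervals in $(-1,1)$. Hence $g(1)/g(-1)\ge(10/9)^{\sqrt Q-2}$.

(b) Apply Lemma \ref{example} with $\tau=t$ and a large constant $\kappa$. With $x'=(x_1,x_2)$ we get $\Lambda=|x'|$ and $\lambda\ge|x'|/(8\kappa^2)$. The solution is nonzero and homogeneous of degree $\beta\le2e^{-\pi\kappa/2}$, so it is not H\"older continuous at the origin with any larger exponent.

If $n\ge3$, let $u$ be independent of the remaining variables and extend $A$ by the block $\Lambda I_{n-2}$. The same cutoffs $\eta_T$ show that $u$ is a weak solution. Since $|x'|\in A_2(\R^n)$, we have $\Lambda_B(\lambda^{-1})_B\le C_n\kappa^2$ for all balls in the domain. Choose $\kappa=\sqrt{Q/C_n}$.
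\end{proof}

\end{document}
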